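\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Soliton resolution for 1D NLS with point nonlinearity]{Soliton resolution and the blow-up rate for the 1D nonlinear Schr\"odinger equation with point nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $H^1$ solutions of arbitrary size to the focusing equation
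$$i\partial_t\psi+\partial_x^2\psi+\delta|\psi|^{p-1}\psi=0,\qquad x\in\R .$$
For $p>3$, Holmer \& Liu proved a global existence/blow-up dichotomy below the mass-energy of the ground state. We remove the threshold. We prove that (1) for $p>3$, every global solution converges in $H^1$ to a free wave plus at most one solitary wave, (2) for $p>3$, every other solution blows up at exactly the self-similar rate, (3) for $1<p<3$, every solution has the same resolution in $\dot H^1\cap L^\infty$, and (4) for $p=3$, a blow-up solution of any mass concentrates faster than the self-similar rate, and its profile tends to the ground state along a sequence of times. All four results rest on a Liouville theorem, proved by analytic continuation in time: a bounded solution that does not radiate is a solitary wave.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the 1D nonlinear Schr\"odinger equation (NLS) with a focusing nonlinearity concentrated at the origin,
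\begin{equation}\label{E:pNLS}
i\partial_t\psi+\partial_x^2\psi+\delta|\psi|^{p-1}\psi=0,\qquad p>1 .
\end{equation}
Throughout we write
$$q(t)=\psi(0,t),\qquad f(t)=|q(t)|^{p-1}q(t),\qquad U(t)=e^{it\partial_x^2}.$$
Thus $\psi$ evolves freely on each half-line, is continuous at $x=0$, and satisfies $\psi_x(0+,t)-\psi_x(0-,t)=-f(t)$. The equation describes a wave crossing a thin nonlinear layer in a linear medium; see \cite{HL1} for references. We will compare each result with what is known for the standard focusing NLS on $\R^d$,
\begin{equation}\label{E:NLS}
i\partial_t\psi+\Delta\psi+|\psi|^{p-1}\psi=0 .
\end{equation}

The scaling $\psi\mapsto\lambda^{1/(p-1)}\psi(\lambda x,\lambda^2t)$ preserves \eqref{E:pNLS} and the $\dot H^{\sigma_c}$ norm, where $\sigma_c=\frac12-\frac1{p-1}$. The $L^2$ critical power is therefore $p=3$. The mass and energy are
$$M(\psi)=\|\psi\|_{L^2}^2,\qquad E(\psi)=\tfrac12\|\psi_x\|_{L^2}^2-\tfrac1{p+1}|\psi(0)|^{p+1}.$$
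We use the local theory of Adami \& Teta \cite{AT}; see also \cite[Theorem 1.1 and \S2]{HL1}. Each $\psi_0\in H^1$ generates a unique maximal solution $\psi\in C((T_-,T_+);H^1)$, which we call an $H^1$ solution. It conserves $M$ and $E$, it depends continuously on $\psi_0$ on compact subintervals of $(T_-,T_+)$, and $\|\psi_x(t)\|_{L^2}\to\infty$ at any finite endpoint.

The solitary waves are $e^{i\theta}e^{i\nu^2t}Q_\nu(x)$, where $\nu>0$ and
\begin{equation}\label{E:Q}
Q_\nu(x)=(2\nu)^{\frac1{p-1}}e^{-\nu|x|},\qquad E(Q_\nu)=\frac{p-3}{4(p+1)}(2\nu)^{\frac{p+1}{p-1}} .
\end{equation}
We put $Q_0=0$, and write $\varphi_0=Q_1$ for the ground state.

Let $p>3$, and consider the scale-invariant ratios
$$\mathcal{ME}=\frac{M(\psi)^{\frac{1-\sigma_c}{\sigma_c}}E(\psi)}{M(\varphi_0)^{\frac{1-\sigma_c}{\sigma_c}}E(\varphi_0)},\qquad
\eta(t)=\frac{\|\psi\|_{L^2}^{\frac{1-\sigma_c}{\sigma_c}}\|\psi_x(t)\|_{L^2}}{\|\varphi_0\|_{L^2}^{\frac{1-\sigma_c}{\sigma_c}}\|\varphi_0'\|_{L^2}} .$$
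Holmer \& Liu \cite[Theorem 1.4]{HL1} proved that if $\mathcal{ME}<1$, then $\eta-1$ keeps its sign, and the solution is global when $\eta<1$ and blows up when $\eta>1$. Adami, Fukuizumi, \& Holmer \cite{AFH} showed that these global solutions scatter. Ardila \cite{Ar} treated $\mathcal{ME}=1$, where convergence to the ground state along a sequence of times is a further possibility. He also gave sufficient conditions for scattering and for blow-up when $\mathcal{ME}>1$. For general data, the soliton resolution conjecture predicts that a global solution splits into solitary waves and a free wave. In the case of \eqref{E:NLS}, Tao \cite{Tao1,Tao2} separated the free wave from a bounded solution, and in high dimensions showed that the rest approaches an attractor, without identifying the attractor. For \eqref{E:pNLS} we prove the conjecture in full, with no hypothesis of size, symmetry, decay or boundedness.

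\begin{theorem}[$L^2$ supercritical blow-up/soliton resolution trichotomy]\label{T:main}
Let $p>3$ and let $\psi$ be any $H^1$ solution of \eqref{E:pNLS}. Exactly one of the following holds.
\begin{enumerate}
\item $T_+<\infty$, and for all $t$ close to $T_+$, with $C$ depending only on $p$,
$$C^{-1}(T_+-t)^{-(1-\sigma_c)/2}\le\|\psi_x(t)\|_{L^2}\le C(T_+-t)^{-(1-\sigma_c)/2}.$$
\item $T_+=\infty$, and there is $\psi_+\in H^1$ with $\|\psi(t)-U(t)\psi_+\|_{H^1}\to0$ as $t\to\infty$.
\item $T_+=\infty$, and there are $\psi_+\in H^1$, a constant $\nu>0$, and a continuous real function $\theta(t)=\nu^2t+o(t)$ such that
\begin{equation}\label{E:resolution}
\lim_{t\to\infty}\|\psi(t)-e^{i\theta(t)}Q_\nu-U(t)\psi_+\|_{H^1}=0 .
\end{equation}
Moreover $M(\psi)=M(Q_\nu)+\|\psi_+\|_{L^2}^2$ and $E(\psi)=E(Q_\nu)+\frac12\|\psi_+'\|_{L^2}^2$.
\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{S:mass}. Case (3) forces $\mathcal{ME}\ge1$, with equality only if $\psi_+=0$. In case (2), $\eta(t)^2\to\frac{p-3}{p+1}\mathcal{ME}$. Hence, given that $\eta-1$ keeps its sign, the part $\mathcal{ME}<1$ of Theorem \ref{T:main} recovers the dichotomy of \cite{HL1} and the scattering theorem of \cite{AFH}. At $\mathcal{ME}=1$, it replaces the sequential convergence in \cite{Ar} by convergence, up to phase, as $t\to\infty$.

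The lower bound in case (1) is \cite[Prop. 1.2]{HL1}, and self-similar solutions of infinite mass were constructed in \cite{HL2}. The upper bound is false for \eqref{E:NLS} in $d\ge2$, as the collapsing rings of Merle, Rapha\"el, \& Szeftel \cite{MRS} show. Here it comes from the following estimate, which also excludes growth in infinite time.

\begin{theorem}[$L^2$ supercritical universal bound]\label{T:universal}
For $p>3$ there is $C=C(p)$ such that every $H^1$ solution, with maximal interval $I$, satisfies
$$\|\psi_x(t)\|_{L^2}^2+|q(t)|^{p+1}\le C\big(E(\psi)_++\dist(t,\partial I)^{-(1-\sigma_c)}\big),\qquad t\in I .$$
Here $E_+=\max(E,0)$, and the last term is $0$ if $I=\R$. Consequently $T_+:H^1\to(0,\infty]$ is continuous, and the data that blow up in finite time form an open set.
\end{theorem}

We prove this in \S\ref{S:blowup}.

For $p<3$, the inequality $|q|^2\le\|\psi\|_{L^2}\|\psi_x\|_{L^2}$ makes all solutions global and bounded in $H^1$. Asymptotic stability of solitary waves for point nonlinearities, under small localized perturbations and spectral conditions, is due to Buslaev, Komech, Kopylova, \& Stuart \cite{BKKS} and Komech, Kopylova, \& Stuart \cite{KKS}. For the Klein--Gordon equation with a point nonlinearity, Komech \& Komech \cite{KK} proved that all finite energy solutions approach the set of solitary waves, locally in space. They apply the Titchmarsh convolution theorem to limit trajectories, whose time spectrum lies in a bounded spectral gap. For \eqref{E:pNLS} the gap is a half-line, so that argument does not apply, and to our knowledge global attraction has remained open; see the survey \cite{Ko}.

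\begin{theorem}[$L^2$ subcritical soliton resolution]\label{T:sub}
Let $1<p<3$ and let $\psi$ be any $H^1$ solution. There are $\psi_+\in H^1$, $\nu\ge0$ and a continuous real function $\theta$ such that, as $t\to\infty$,
$$\psi(t)-e^{i\theta(t)}Q_\nu-U(t)\psi_+\to0\quad\text{in }\dot H^1\cap L^\infty .$$
If $p<1+\sqrt2$ and $\nu>0$, the convergence holds in $H^1$.
\end{theorem}

The two assertions are proved in \S\ref{S:energy} and \S\ref{S:mass}. We make no claim about convergence in $L^2$ in the remaining subcritical cases.

For the $L^2$ critical case of \eqref{E:NLS}, Merle \& Rapha\"el \cite{MR} identified the blow-up profile when the mass is near that of the ground state, and Kwak \& Kwon \cite{KwK} recently excluded self-similar blow-up at any mass. For \eqref{E:pNLS}, \cite[Theorem 1.8]{HL1} shows that the profile is close to $\varphi_0$ when the mass is close to $M(\varphi_0)$. Without that restriction we have

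\begin{theorem}[$L^2$ critical blow-up at arbitrary mass]\label{T:critical}
Let $p=3$ and let $\psi$ be an $H^1$ solution with $T_+<\infty$. Then $(T_+-t)^{1/2}\|\psi_x(t)\|_{L^2}\to\infty$ as $t\nearrow T_+$. Moreover, there are $t_n\to T_+$, $\rho_n\to0$ and $\theta\in\R$ such that
$$\rho_n^{1/2}\psi(\rho_nx,t_n)\to e^{i\theta}\varphi_0(x)\quad\text{in }\dot H^1\cap L^\infty .$$
\end{theorem}

The proof is in \S\ref{S:blowup}. It does not give the profile along every sequence of times.

We now state the rigidity theorem behind these results. A \emph{$K$-bounded solution} on an interval $I$ is a continuous function $\psi$ on $\R\times I$ that solves \eqref{E:pNLS} in distributions and satisfies $|q(t)|+\|\psi_x(t)\|_{L^2}\le K$ for all $t\in I$. Its mass may be infinite. A bounded solution on $\R$ is \emph{nonradiating} if $U(-t)\psi_x(t)\wto0$ in $L^2$ both as $t\to+\infty$ and as $t\to-\infty$.

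\begin{theorem}[Liouville theorem]\label{T:Liouville}
Let $p>1$. Every nonradiating bounded solution equals $e^{i\theta}e^{i\nu^2t}Q_\nu$ for some $\theta\in\R$ and $\nu\ge0$.
\end{theorem}

The proof, in \S\ref{S:Liouville}, is the main new step. For such a solution, $q$ and $f$ extend holomorphically to $\Im t>0$, and $f$ is a half derivative of $q$. The quotient $f/q=|q|^{p-1}$ is real on the real axis, which lets us continue $q$ and $f$ below the axis by reflection. At the mirror image of a pole of $f/q$, the orders of singularity of $f$ and $q$ would differ by an integer, whereas a half derivative changes the order by $\frac12$. So there are no poles, and $f/q$ turns out to be constant.

Several surrounding ideas are borrowed. The study of the time spectrum of limit trajectories comes from \cite{KK}. Classifying nonradiating solutions is the route to soliton resolution taken by Duyckaerts, Kenig, \& Merle \cite{DKM} for the wave equation. The extraction of the free wave, and the pairing of the forward and backward Duhamel formulas, follow \cite{Tao1,Tao2}. Passing from a Liouville theorem to a universal bound is the method of Pol\'a\v{c}ik, Quittner, \& Souplet \cite{PQS}.

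\section{Bounded solutions and radiation}\label{S:bounded}

Our conventions are $\hat g(\xi)=\int e^{-ix\xi}g\,dx$, in either space or time, and $\la g,h\ra=\int g\bar h$. Fractional powers are principal unless stated otherwise, and
$$c_0=\frac{e^{-i\pi/4}}{2\sqrt\pi}.$$
Recall that as $|t|\to\infty$, $U(t)g\wto0$ for $g\in L^2$, and $\|U(t)g\|_{L^\infty}\to0$ for $g\in H^1$.

A $K$-bounded solution satisfies $|\psi|\le K(1+|x|^{1/2})$. So Duhamel's formula holds in tempered distributions, and for Schwartz $g$,
\begin{equation}\label{E:weak}
\frac{d}{dt}\int\psi g\,dx=if(t)g(0)-i\int\psi_xg'\,dx .
\end{equation}

\begin{lemma}\label{L:compact}
A $K$-bounded solution satisfies, with $C=C(K,p)$,
\begin{align}
|\psi(x,t)-\psi(x',t')|&\le C(|x-x'|^{1/2}+|t-t'|^{1/4}) &&\text{if }|t-t'|\le1,\label{E:Holder}\\
\Big|\int_t^{t'}f(s)\,ds\Big|&\le C|t-t'|^{3/4} &&\text{if }|t-t'|\ge1.\label{E:mean}
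\end{align}
Let $\psi_n$ be $K$-bounded solutions on intervals that exhaust $\R$. Then a subsequence converges locally uniformly to a $K$-bounded solution $\Psi$ on $\R$. For every $t$ we have $\partial_x\psi_n(t)\wto\Psi_x(t)$ in $L^2$, and hence $E(\Psi(t))\le\liminf E(\psi_n(t))$.
\end{lemma}

\begin{proof}
The estimate in $x$ is Cauchy--Schwarz. Take $g\in C_c^\infty$ with $g(0)=\int g=1$, and let $\ell=|t-t'|^{1/2}$. Convolution with $\ell^{-1}g(\cdot/\ell)$ changes $\psi$ by $O(\ell^{1/2})$. By \eqref{E:weak}, the convolved function has time derivative $O(\ell^{-1}+\ell^{-3/2})$. This gives \eqref{E:Holder}. For $\ell\ge1$, integrating \eqref{E:weak} with test function $g(x/\ell)$ gives $|\int_t^{t'}f|\le C\ell^{3/2}+C|t-t'|\ell^{-1/2}$, which is \eqref{E:mean}. The rest follows from \eqref{E:Holder} and the Arzel\`a--Ascoli theorem.
\end{proof}

Next we consider the linear equation
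\begin{equation}\label{E:lin}
iX_t+X_{xx}=F(t)\delta',
\end{equation}
always with $F$ bounded and continuous, and $X$ bounded and weakly continuous in $L^2$. It is equivalent to
\begin{equation}\label{E:linF}
e^{it\xi^2}\hat X(\xi,t)\Big|_{t=t_1}^{t=t_2}=\xi\int_{t_1}^{t_2}e^{is\xi^2}F(s)\,ds .
\end{equation}
A solution on $\R$ is called nonradiating if $U(-t)X(t)\wto0$ as $t\to\pm\infty$.

There are two examples. If $\psi$ is a bounded solution of \eqref{E:pNLS}, then $X=\psi_x$ solves \eqref{E:lin} with $F=-f$. If $\psi$ is an $H^1$ solution, its odd part evolves freely, and its even part $\psi_e$ gives
\begin{equation}\label{E:zeta}
\zeta=(\sgn x)\psi_e,\qquad i\zeta_t+\zeta_{xx}=2q(t)\delta' .
\end{equation}
Indeed, \eqref{E:weak} then holds for test functions in $H^1$. Using $(\sgn x)g$ with $g$ odd and Schwartz, we find
\begin{equation}\label{E:zeta-weak}
\frac d{dt}\int\zeta g\,dx=2iq(t)g'(0)+i\int\zeta g''\,dx,
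\end{equation}
and for even $g$ all terms in \eqref{E:zeta-weak} vanish.

Fix $0\le\vartheta\in C_c^\infty(\R\setminus\{0\})$ with $\sum_{N\in2^{\mathbb Z}}\vartheta(\xi/N)=1$ for $\xi\ne0$. Let $P_N$ be the multiplier with symbol $\vartheta(\xi/N)$.

\begin{lemma}\label{L:radiation}
Let $X$ solve \eqref{E:lin} on $[0,\infty)$.
\begin{enumerate}
\item $U(-t)X(t)$ has a weak limit $X_+$ in $L^2$ as $t\to\infty$.
\item Suppose that $t_n\to\infty$, that $F(t_n+\cdot)\to F_\infty$ locally uniformly, and that $X(t_n+t)\wto X_\infty(t)$ for every $t$. Then $X_\infty$ is a nonradiating solution with source $F_\infty$.
\item Let $B_N(t)=\la P_N(X(t)-U(t)X(0)),\,X(t)-U(t)X_+\ra$. If, in addition to the hypotheses of (2), $\sum_{N\le1}\sup_t|B_N(t)|<\infty$, then $X(t_n)-U(t_n)X_+\to X_\infty(0)$ strongly in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $g$ with $\hat g\in C_c^\infty(\R\setminus\{0\})$ are dense in $L^2$. For such $g$, the function $\gamma(s)=\frac1{2\pi}\int\xi e^{is\xi^2}\overline{\hat g(\xi)}\,d\xi$ is Schwartz. By \eqref{E:linF}, for any $a\in\R$,
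$$\la X(s),U(s-a)g\ra\Big|_{s=s_1}^{s=s_2}=\int_{s_1}^{s_2}F(s)\gamma(s-a)\,ds .$$
With $a=0$ this proves (1). Now take $a=t_n$, and let $(s_1,s_2)$ be $(0,t_n+t)$ and then $(t_n+t,\infty)$. Since $U(t_n)X(0)$ and $U(t_n)X_+$ tend weakly to $0$, we get
$$\la X_\infty(t),U(t)g\ra=\int_{-\infty}^tF_\infty\gamma\,ds=-\int_t^\infty F_\infty\gamma\,ds .$$
As \eqref{E:lin} passes to the limit, (2) follows.

Let $\Gamma(\sigma)=\frac1{2\pi}\int\vartheta(\xi)\xi^2e^{i\sigma\xi^2}d\xi$, also a Schwartz function. Use \eqref{E:linF} on $[0,t]$ and on $[t,T]$, and let $T\to\infty$. This gives
\begin{equation}\label{E:BN}
B_N(t)=-\int_0^t\!\int_t^\infty N^3\Gamma(N^2(s-s'))F(s)\overline{F(s')}\,ds'\,ds .
\end{equation}
In particular $|B_N(t)|\le CN^{-1}$, so the sum of $\sup_t|B_N(t)|$ over all $N$ is finite. Because $X_\infty$ is nonradiating, the same calculation expresses $\la P_NX_\infty(0),X_\infty(0)\ra$ as the integral \eqref{E:BN} over $s<0<s'$, with $F_\infty$ in place of $F$. Dominated convergence, first in $(s,s')$ and then in $N$, yields $\sum_NB_N(t_n)\to\|X_\infty(0)\|_{L^2}^2$. On the other hand,
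$$\sum_NB_N(t)=\|X(t)-U(t)X_+\|_{L^2}^2+\la X_+-X(0),U(-t)X(t)-X_+\ra,$$
and the last term tends to $0$. So $X(t_n)-U(t_n)X_+$ converges weakly to $X_\infty(0)$ with convergence of norms.
\end{proof}

\section{The Liouville theorem}\label{S:Liouville}

In this section $\psi$ is a nonradiating bounded solution. Let $\HH$ be the upper half-plane, and let $\mathcal A$ be the algebra of bounded continuous functions on $\overline\HH$ that are holomorphic in $\HH$. We use standard facts about $H^\infty(\HH)$; see \cite[Ch. II]{Ga}. A bounded continuous function on $\R$ extends to an element of $\mathcal A$ exactly when its Fourier transform is supported in $[0,\infty)$. An element of $\mathcal A$ is bounded by its supremum on $\R$, and it is zero if it vanishes on an interval.

\begin{lemma}\label{L:Abel}
The functions $q$ and $f$ extend to elements of $\mathcal A$, and
\begin{equation}\label{E:symbol}
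\hat f(\tau)=2\sqrt\tau\,\hat q(\tau)\quad\text{as distributions on }(0,\infty).
\end{equation}
Let $k(\sigma)=(\sigma-1)_+^{-1/2}-\sigma^{-1/2}\in L^1(0,\infty)$. For all $w,h\in\overline\HH$,
\begin{equation}\label{E:Abel}
q(w+h)-q(w)=c_0h^{1/2}\int_0^\infty k(\sigma)f(w+\sigma h)\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Fix $h>0$. Since $(e^{-ih\xi^2}-1)/(i\xi)$ is smooth and in $L^2$, there is $g_h\in L^2$ such that $((U(h)-1)g)(0)=\la g',g_h\ra$ whenever $g'\in L^2$. Evaluate Duhamel's formula at $x=0$, starting from a time $t_0<t$:
\begin{align*}
q(t+h)-q(t)={}&\la U(t-t_0)\psi_x(t_0),g_h\ra\\
&+\bar c_0\int_{t_0}^\infty\big[(t+h-s)_+^{-1/2}-(t-s)_+^{-1/2}\big]f(s)\,ds .
\end{align*}
The first term tends to $0$ as $t_0\to-\infty$. Arguing in the same way with $t_0\to+\infty$, we obtain
\begin{equation}\label{E:two}
q(\cdot+h)-q=k_h^-*f=k_h^+*f,
\end{equation}
with the $L^1$ kernels
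$$k_h^-(s)=\bar c_0\big[(s+h)_+^{-1/2}-s_+^{-1/2}\big],\qquad k_h^+(s)=c_0\big[(-s-h)_+^{-1/2}-(-s)_+^{-1/2}\big].$$
Their Fourier transforms are
$$\widehat{k_h^\pm}(\tau)=\frac{e^{ih\tau}-1}{2|\tau|^{1/2}}\times\begin{cases}1,&\tau>0,\\ \mp i,&\tau<0.\end{cases}$$
These are smooth away from $0$, and near any given $\tau\ne0$ we can choose $h$ so that $e^{ih\tau}\ne1$. Thus \eqref{E:two} gives $\hat f=0$ on $(-\infty,0)$, then $\hat q=0$ there, and also \eqref{E:symbol}.

For $w\in\R$ and $h>0$, \eqref{E:Abel} is \eqref{E:two} with the kernel $k_h^+$. In each of $w$ and $h$, both sides of \eqref{E:Abel} are holomorphic in $\HH$ and continuous on $\overline\HH$. So the identity extends, first in $w$ and then in $h$.
\end{proof}

The next lemma is a strong unique continuation statement, in the spirit of those for fractional Schr\"odinger operators \cite{Ru}. Here an elementary estimate suffices.

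\begin{lemma}\label{L:zeros}
Suppose $q\not\equiv0$ and $q(t_0)=0$ with $t_0\in\R$. Then there are an integer $j\ge1$ and $d\ne0$ such that $q(t_0+h)=dh^j(1+o(1))$ as $h\to0$ in $\overline\HH$.
\end{lemma}

\begin{proof}
Take $t_0=0$. Let $L=\|q\|_{L^\infty}^{p-1}$, so that $|f|\le L|q|$ on $\R$. For $\beta\ge0$ put $A_\beta=\sup_{t\in\R\setminus\{0\}}|t|^{-\beta}|f(t)|$. The set of $\beta$ with $A_\beta<\infty$ is an interval containing $0$. Applying the maximum principle to $(z+i\epsilon)^{-\beta}f(z)$ and letting $\epsilon\to0$ gives $|f(z)|\le A_\beta|z|^\beta$ on $\overline\HH$.

For $\sigma>1$ we have $(\sigma-1)^{-1/2}=\sum_{j\ge0}b_j\sigma^{-j-1/2}$, where $b_j=4^{-j}\binom{2j}{j}\le(j+1)^{-1/2}$. Suppose that $A_\beta<\infty$ and $\beta+\frac12\notin\mathbb Z$. For $1\le j<\beta+\frac12$ define
$$d_j=c_0b_j\int_0^\infty z^{-j-1/2}f(z)\,dz .$$
The integral converges absolutely, and by Cauchy's theorem it may be taken along any ray in $\overline\HH$. Hence $d_jh^j=c_0h^{1/2}\int_0^\infty b_j\sigma^{-j-1/2}f(\sigma h)\,d\sigma$. Integrating term by term on $(0,1)$ and on $(1,\infty)$,
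$$\int_0^\infty\Big|k(\sigma)-\sum_{1\le j<\beta+1/2}b_j\sigma^{-j-1/2}\Big|\sigma^\beta\,d\sigma=\sum_{j\ge0}\frac{b_j}{|j-\beta-\frac12|}=:\epsilon(\beta)<\infty .$$
So \eqref{E:Abel} with $w=0$ gives
\begin{equation}\label{E:Taylor}
\Big|q(h)-\sum_{1\le j<\beta+1/2}d_jh^j\Big|\le\epsilon(\beta)A_\beta|h|^{\beta+1/2},\qquad h\in\overline\HH .
\end{equation}
If for some such $\beta$ one of the $d_j$ is nonzero, the lemma follows.

Otherwise \eqref{E:Taylor} gives $A_{\beta+1/2}\le L\epsilon(\beta)A_\beta$ for every such $\beta$, so all $A_\beta$ are finite. For integers $n$, treating $|t|\le1$ and $|t|\ge1$ separately,
$$A_n\le\max(A_{n+1/2},A_0)\le\max(L\epsilon(n)A_n,A_0).$$
The sequence $\epsilon(n)$ is the convolution of a sequence in $\ell^3$ with one in $\ell^{3/2}$, so it tends to $0$. Therefore $A_n\le A_0$ for all large $n$, and $f=0$ on $(-1,1)$. Then $f\equiv0$ and $q\equiv0$, contrary to the hypothesis.
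\end{proof}

\begin{lemma}\label{L:poles}
If $q\not\equiv0$, then $V=f/q$ has no pole in $\HH$.
\end{lemma}

\begin{proof}
Suppose that $z_0\in\HH$ is a pole of order $m\ge1$. The zeros of $qf$ are isolated in $\HH$, and by Lemma \ref{L:zeros} its real zeros are countable. So there is $t_0\in\R$ such that $qf\ne0$ on the segment $[t_0,z_0)$. Choose an open interval $J\ni t_0$ so short that $qf\ne0$ on $\Omega\cup J$, where $\Omega$ is the open triangle with base $J$ and apex $z_0$.

On $J$ we have $V=|q|^{p-1}>0$. Define powers of $V$ on $\Omega\cup J$ by the logarithm that is real on $J$, so that $V^{2/(p-1)}=|q|^2$ on $J$. On the reflected triangle $\Omega^*=\{z:\bar z\in\Omega\}$ put
\begin{equation}\label{E:reflect}
q(z)=\overline{V(\bar z)^{2/(p-1)}/q(\bar z)},\qquad f(z)=\overline{V(\bar z)}\,q(z).
\end{equation}
These functions are holomorphic, and their boundary values on $J$ are $q$ and $f$. By Morera's theorem, they continue $q$ and $f$ to $\HH\cup J\cup\Omega^*$.

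Let $h=(t_0-\bar z_0)/|t_0-\bar z_0|\in\HH$ and $w_r=\bar z_0+rh$. The ray $\{w_r:r>0\}$ lies in $\HH\cup J\cup\Omega^*$. With this $h$, both sides of \eqref{E:Abel} are holomorphic in $w$ near each $w_r$, because $k\in L^1$ and $f$ is bounded in $\HH$. They agree when $w_r\in\HH$, and hence for all $r>0$. Now $q(w_{r+1})$ and the part $\sigma>1$ of the integral stay bounded as $r\to0$. Therefore
\begin{equation}\label{E:near-pole}
q(w_r)=c_0h^{1/2}\int_0^1\sigma^{-1/2}f(w_{r+\sigma})\,d\sigma+O(1).
\end{equation}
Let $l$ be the order of the zero of $q$ at $z_0$. By \eqref{E:reflect}, as $r\to0$,
$$f(w_r)=Ar^{-b}(1+o(1)),\qquad A\ne0,\qquad b=m+\frac{2m}{p-1}+l>1 .$$
Substituting $\sigma=rs$ in \eqref{E:near-pole} and using dominated convergence,
$$r^{b-1/2}q(w_r)\to c_0h^{1/2}A\int_0^\infty s^{-1/2}(1+s)^{-b}\,ds\ne0 .$$
Thus $|f(w_r)/q(w_r)|$ is comparable to $r^{-1/2}$. By \eqref{E:reflect} it equals $|V(\bar w_r)|$, which is comparable to $r^{-m}$. This is impossible, since $m$ is an integer.
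\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Liouville}]
Suppose first that $q\not\equiv0$. Write the canonical factorization $q=e^{iaz}BSO$, where $a\ge0$, $B$ is a Blaschke product, $S$ is the singular inner function of a measure on $\R$, and $O$ is outer. At almost every point for that measure, $S$ has nontangential limit $0$. So the measure is carried by the real zeros of $q$, which are isolated by Lemma \ref{L:zeros}. An atom at $t_0$ would give $|q(t_0+iy)|\le Ce^{-c/y}$, which the same lemma forbids. Hence $S=1$.

We claim that $e^{-iaz}f$ is bounded in $\HH$, and may assume $a>0$. Since $\hat q$ is supported in $[a,\infty)$, \eqref{E:symbol} shows that $\hat f$ is supported in $\{0\}\cup[a,\infty)$. As $f$ is bounded, it is a constant plus a bounded function with Fourier support in $[a,\infty)$. The latter has a bounded primitive, so the constant is zero by \eqref{E:mean}. This proves the claim.

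By the claim and Lemma \ref{L:poles}, $f=e^{iaz}Bf_1$ with $f_1\in H^\infty(\HH)$. Almost everywhere on $\R$ we have $|f_1|=|f|\le L|q|=L|O|$, with $L=\|q\|_{L^\infty}^{p-1}$. Since $O$ is outer, $|f_1|\le L|O|$ in $\HH$. So $V=f_1/O$ is a bounded holomorphic function whose boundary values $|q|^{p-1}$ are real. It is therefore a constant $2\nu$, with $\nu>0$.

Now \eqref{E:symbol} reads $(\sqrt\tau-\nu)\hat q=0$ on $(0,\infty)$. So $\hat q$ is supported in $\{0,\nu^2\}$, and since $q$ is bounded, $q=C_0+C_1e^{i\nu^2t}$. By \eqref{E:mean} and $f=2\nu q$, we have $C_0=0$. Also $|C_1|^{p-1}=2\nu$. Thus $q=e^{i\theta}e^{i\nu^2t}Q_\nu(0)$ for some $\theta$. If $q\equiv0$, this holds with $\nu=0$.

The difference $\psi-e^{i\theta}e^{i\nu^2t}Q_\nu$ vanishes at $x=0$. Its $x$-derivative is a nonradiating solution of \eqref{E:lin} with $F=0$, so it is zero.
\end{proof}

Lemma \ref{L:compact}, Lemma \ref{L:radiation}(2) with $X=\psi_x$, and Theorem \ref{T:Liouville} together give the following.

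\begin{proposition}[limit trajectories]\label{P:limit}
Let $p>1$, let $\psi$ be a bounded solution on $[0,\infty)$, and let $t_n\to\infty$. There are $\theta\in\R$, $\nu\ge0$ and a subsequence along which $\psi(x,t_n+t)\to e^{i\theta}e^{i\nu^2t}Q_\nu(x)$ in the sense of Lemma \ref{L:compact}.
\end{proposition}

By the symmetry $\psi\mapsto\overline{\psi(x,-t)}$, the same holds on $(-\infty,0]$ for $t_n\to-\infty$.

\section{$L^2$ supercritical and $L^2$ critical blow-up}\label{S:blowup}

This section contains the proofs of Theorems \ref{T:universal} and \ref{T:critical}, and of the rate in Theorem \ref{T:main}(1).

\begin{lemma}\label{L:nonpositive}
Let $p\ge3$, and let $\Psi$ be a bounded solution on $\R$ with $E(\Psi(t))\le0$ for all $t$. Then $\Psi=e^{i\theta}e^{i\nu^2t}Q_\nu$ for some $\theta\in\R$ and $\nu\ge0$.
\end{lemma}

\begin{proof}
Let $t_n\to\pm\infty$, and pass to a subsequence as in Prop. \ref{P:limit}, with parameters $\theta',\nu'$. Since $E(\Psi(t_n))\le0\le E(Q_{\nu'})$,
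$$\limsup_{n\to\infty}\|\Psi_x(t_n)\|_{L^2}^2\le\tfrac2{p+1}Q_{\nu'}(0)^{p+1}\le\|Q_{\nu'}'\|_{L^2}^2 .$$
So the weak convergence of $\Psi_x(t_n)$ is strong, and $U(-t_n)\Psi_x(t_n)\wto0$. The original sequence was arbitrary. Hence $\Psi$ is nonradiating, and Theorem \ref{T:Liouville} applies.
\end{proof}

For an $H^1$ solution put $\Lambda(t)=|q(t)|^{2(p-1)}$. If $\Lambda(t_0)>0$, the \emph{rescaling of $\psi$ at $t_0$} is the solution
$$v(x,t)=\lambda^{\frac1{p-1}}\psi(\lambda x,t_0+\lambda^2t),\qquad\lambda=\Lambda(t_0)^{-1/2}.$$
Since $1-\sigma_c=\frac{p+1}{2(p-1)}$, it satisfies $|v(0,0)|=1$ and $E(v)=\Lambda(t_0)^{-(1-\sigma_c)}E(\psi)$. Conservation of energy takes the form
\begin{equation}\label{E:energy}
\|\psi_x(t)\|_{L^2}^2=2E(\psi)+\tfrac2{p+1}\Lambda(t)^{1-\sigma_c}.
\end{equation}

\begin{lemma}\label{L:doubling}
Let $p\ge3$. Let $\psi_n$ be $H^1$ solutions with maximal intervals $I_n$, and let $s_n\in I_n$ satisfy
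\begin{equation}\label{E:large}
\Lambda_n(s_n)>n\big(E(\psi_n)_+^{1/(1-\sigma_c)}+\dist(s_n,\partial I_n)^{-1}\big).
\end{equation}
Then $p=3$. Moreover, there are $t_n$ with $|t_n-s_n|<\dist(s_n,\partial I_n)$ such that, along a subsequence, the rescalings $v_n$ of $\psi_n$ at $t_n$ satisfy $\partial_xv_n(\cdot,0)\to e^{i\theta}Q_{1/2}'$ in $L^2$ for some $\theta$.
\end{lemma}

\begin{proof}
Let $r_n=n/\Lambda_n(s_n)<\dist(s_n,\partial I_n)$. Let $t_n$ maximize $(r_n-|t-s_n|)\Lambda_n(t)$ on $|t-s_n|\le r_n$, and put $\ell_n=r_n-|t_n-s_n|$. Then $\ell_n\Lambda_n(t_n)\ge n$, $\Lambda_n(t_n)\ge\Lambda_n(s_n)$, and $\Lambda_n(t)\le2\Lambda_n(t_n)$ for $|t-t_n|\le\ell_n/2$. It follows that
$$|v_n(0,t)|^{2(p-1)}\le2\quad\text{for }|t|\le n/2,\qquad E(v_n)\le n^{-(1-\sigma_c)} .$$
By \eqref{E:energy}, $v_n$ is $K$-bounded on $[-n/2,n/2]$ with $K=K(p)$. Lemma \ref{L:compact} gives a limit $\Psi$ with $|\Psi(0,0)|=1$ and $E(\Psi(t))\le0$ for all $t$. By Lemma \ref{L:nonpositive}, $\Psi(\cdot,0)=e^{i\theta}Q_{1/2}$. So $E(Q_{1/2})\le0$, and \eqref{E:Q} forces $p=3$. Finally, \eqref{E:energy} gives $\limsup\|\partial_xv_n(\cdot,0)\|_{L^2}^2\le\frac12=\|Q_{1/2}'\|_{L^2}^2$, so the weak convergence is strong.
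\end{proof}

\begin{proof}[Proof of Theorem \ref{T:universal}]
For $p>3$, Lemma \ref{L:doubling} shows that no sequence satisfies \eqref{E:large}. Hence there is $C(p)$ with $\Lambda(t)\le C(E(\psi)_+^{1/(1-\sigma_c)}+\dist(t,\partial I)^{-1})$ for all solutions and all $t\in I$. With \eqref{E:energy}, this is the stated bound.

The local theory makes $T_+$ lower semicontinuous. Suppose that $\psi_{0,n}\to\psi_0$ in $H^1$ and $T_+(\psi_0)<T<T_+(\psi_{0,n})$ for all $n$. The bound just proved controls $\|\partial_x\psi_n(t)\|_{L^2}$ uniformly for $\frac12T_+(\psi_0)\le t<T_+(\psi_0)$. By continuous dependence it controls $\|\psi_x(t)\|_{L^2}$ there as well, which contradicts blow-up.
\end{proof}

\begin{proof}[Proof of the rate in Theorem \ref{T:main}(1)]
The upper bound follows from Theorem \ref{T:universal}. We include an argument for the lower bound that is valid for $p\ge3$. By \eqref{E:energy}, $\Lambda(t_0)\to\infty$ as $t_0\nearrow T_+$. So for $t_0$ near $T_+$, the rescaling $v$ at $t_0$ has $|E(v)|\le1$. It is $K(p)$-bounded, and cannot blow up, as long as $|v(0,t)|\le2$. By \eqref{E:Holder} and continuity, there is $s_0=s_0(p)>0$ such that $v$ exists on $[0,s_0]$ and
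\begin{equation}\label{E:persist}
|v(0,t)-v(0,0)|\le\tfrac12\qquad\text{for }0\le t\le s_0 .
\end{equation}
In particular $(T_+-t_0)\Lambda(t_0)\ge s_0$, and \eqref{E:energy} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:critical}]
Integrate \eqref{E:zeta-weak} from $t$ to $t'$ with test function $\ell g(x/\ell)$, where $g'(0)=1$ and $\ell=|t-t'|^{1/2}$. Conservation of mass gives $|\int_t^{t'}q|\le C|t-t'|^{3/4}$ on $[0,T_+)$. So there is a $\frac34$-H\"older function $G$ on $\R$ that is constant on $(-\infty,0]$, vanishes on $[T_+,\infty)$, and satisfies $G'=q$ on $(0,T_+)$. By \eqref{E:linF} for $\zeta$, the function $\xi\int_0^Te^{is\xi^2}q\,ds$ is bounded in $L^2_\xi$, uniformly in $T<T_+$. As $T\nearrow T_+$ it converges pointwise to $\xi\widehat{G'}(-\xi^2)$, as one sees by integrating by parts. Fatou's lemma gives
\begin{equation}\label{E:negfreq}
\int_{-\infty}^0|\tau|^{1/2}|\widehat{G'}(\tau)|^2\,d\tau<\infty .
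\end{equation}

Suppose that $(T_+-t_n)\Lambda(t_n)\le C_0$ for some sequence $t_n\nearrow T_+$. Put $\lambda_n=\Lambda(t_n)^{-1/2}\to0$ and $G_n(t)=\lambda_n^{-3/2}G(t_n+\lambda_n^2t)$. These functions are uniformly $\frac34$-H\"older and vanish for $t\ge C_0$. A subsequence converges to some $G_\infty$, locally uniformly and in tempered distributions. For each $\epsilon>0$, \eqref{E:negfreq} gives
$$\int_{-\infty}^{-\epsilon}|\tau|^{1/2}|\widehat{G_n'}|^2\,d\tau=\int_{-\infty}^{-\epsilon/\lambda_n^2}|\tau|^{1/2}|\widehat{G'}|^2\,d\tau\to0 .$$
Thus $\widehat{G_\infty}$ is supported in $[0,\infty)$. The bounded function $G_\infty(\cdot+s_0)-G_\infty$ then lies in $\mathcal A$ and vanishes on a half-line, so it is zero. But on $[0,s_0]$, $G_n'$ is the value at $x=0$ of the rescaling at $t_n$. So \eqref{E:persist} gives $|G_n(s_0)-G_n(0)|\ge s_0/2$, a contradiction.

Hence $(T_+-t)\Lambda(t)\to\infty$, and \eqref{E:energy} gives the first assertion. We can now choose $s_n\nearrow T_+$ satisfying \eqref{E:large} with $\psi_n=\psi$. Take $t_n$ from Lemma \ref{L:doubling} and $\rho_n=2\Lambda(t_n)^{-1/2}$. Since $\sqrt2\,Q_{1/2}(2x)=\varphi_0(x)$, we obtain convergence in $\dot H^1$. The sequence is bounded in $L^2$, so it also converges in $L^\infty$.
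\end{proof}

\section{Soliton resolution in $\dot H^1$}\label{S:energy}

The next proposition contains the first assertion of Theorem \ref{T:sub}.

\begin{proposition}\label{P:H1dot}
Let $p\ne3$ and let $\psi$ be an $H^1$ solution with $T_+=\infty$. Then $U(-t)\psi(t)\wto\psi_+$ in $H^1$ for some $\psi_+$. There are $\nu\ge0$ and a continuous $\theta(t)=\nu^2t+o(t)$ such that
\begin{gather}
\psi(t)-e^{i\theta(t)}Q_\nu-U(t)\psi_+\to0\quad\text{in }\dot H^1\cap L^\infty,\label{E:H1dot}\\
E(\psi)=E(Q_\nu)+\tfrac12\|\psi_+'\|_{L^2}^2 .\label{E:split}
\end{gather}
Moreover $|q(t)|\to Q_\nu(0)$. If $\nu>0$, then $\theta(t)=\arg q(t)$ for large $t$, and $q(t+s)/q(t)\to e^{i\nu^2s}$ locally uniformly in $s$.
\end{proposition}

\begin{proof}
The solution is bounded in $H^1$ on $[0,\infty)$; for $p>3$ this is Theorem \ref{T:universal}. Apply Lemma \ref{L:radiation} to $X=\psi_x$. Every weak limit point of $U(-t)\psi(t)$ in $H^1$ has derivative $X_+$, so the limit $\psi_+$ exists. From its definition, $|B_N(t)|\le CN^2M(\psi)$.

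Given $t_n\to\infty$, pass to a subsequence as in Prop. \ref{P:limit}. By Lemma \ref{L:radiation}(3), $\psi(t_n)-U(t_n)\psi_+\to e^{i\theta}Q_\nu$ in $\dot H^1$. By the $L^2$ bound, this holds in $L^\infty$ too. Letting $n\to\infty$ in $E(\psi(t_n))$ gives \eqref{E:split}. For $p\ne3$ the map $\nu\mapsto E(Q_\nu)$ is injective on $[0,\infty)$, so $\nu$ does not depend on the sequence. The assertions about the limits of $|q(t)|$ and $q(t+s)/q(t)$ follow.

If $\nu=0$ put $\theta(t)=0$. If $\nu>0$, let $\theta(t)$ be a continuous argument of $q(t)$ for large $t$. Then $\theta(t+s)-\theta(t)\to\nu^2s$ locally uniformly in $s$, so $\theta(t)=\nu^2t+o(t)$. Along each subsequence above, $e^{i\theta(t_n)}Q_\nu\to e^{i\theta}Q_\nu$. This proves \eqref{E:H1dot}.
\end{proof}

\section{Soliton resolution in $L^2$}\label{S:mass}

It remains to show that no mass is left behind at zero frequency. When $\nu>0$, this follows from a cancellation estimate for $q$.

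\begin{proposition}\label{P:cancel}
In Prop. \ref{P:H1dot}, suppose that $\nu>0$ and $p-1\notin[\sqrt2,2]$. Then there is $C=C(\psi)$ such that
$$\Big|\int_{t_1}^{t_2}q(t)\,dt\Big|\le C(1+t_2-t_1)^{2/3}\qquad\text{for all }0\le t_1\le t_2 .$$
\end{proposition}

We will show that the deviation of $q$ from a modulated solitary wave lies in $L^3_t$. The condition on $p$ says that the linearized equation has no nonzero real frequency of oscillation; compare the spectral analysis in \cite{BKKS,KKS}. The unstable mode present for $p>3$ does no harm, because we invert the linearization on bounded functions on the whole time axis.

\begin{proof}
By scaling, take $\nu=1$. Put $\kappa=p-1$ and $y=q/\varphi_0(0)$.

\smallskip\noindent\emph{Step 1. An equation on the whole line.}
For bounded $g$ define
$$\D g(t)=c_0\int_0^\infty\big(g(t)-g(t-s)\big)s^{-3/2}\,ds .$$
This means the limit as $r\to0$ of the integrals over $s>r$, which exists when tested against $C_c^1$ functions. The product identities below are obtained for the truncated integrals and then passed to the limit. The operator $\D$ is convolution with a compactly supported distribution plus an $L^1$ function. Its symbol is $d(\tau)=e^{-i\pi/4}(i\tau)^{1/2}$, which equals $\sqrt\tau$ for $\tau\ge0$ and $-i\sqrt{|\tau|}$ for $\tau\le0$.

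Let $q_0(t)=(U(t)\psi_0)(0)$, and redefine $q$ to be $q_0$ for $t<0$. Duhamel's formula becomes $q=q_0+\bar c_0\,t_+^{-1/2}*(f\mathbf 1_{t>0})$, so $2\D q=2\D q_0+f\mathbf 1_{t>0}$. The substitution $\tau=-\xi^2$ and Plancherel's theorem give $\|\D q_0\|_{H^{1/4}}\le C\|\psi_0\|_{H^1}$. Since $H^{1/4}\subset L^3$,
$$\D y-|y|^\kappa y\,\mathbf 1_{t>0}\in L^3(\R).$$

Let $\epsilon>0$ be small, depending only on $p$, and let $T$ be large. Take a smooth $0\le\chi\le1$ that is $0$ for $t\le T$ and $1$ for $t\ge T+1$. Put
$$y_*(t)=e^{i(t-T)}y(T)/|y(T)|,\qquad Y=\chi y+(1-\chi)y_* .$$
Then $\D y_*=y_*=|y_*|^\kappa y_*$. For bounded $g$,
$$\D(\chi g)-\chi\D g=c_0\int_0^\infty(\chi(t)-\chi(t-s))g(t-s)s^{-3/2}\,ds=O\big((1+|t-T|)^{-1/2}\big).$$
This lies in $L^3$, and so
\begin{equation}\label{E:Y}
\D Y-|Y|^\kappa Y\in L^3(\R).
\end{equation}
By Prop. \ref{P:H1dot}, if $T$ is large enough then $Y=e^{it+w(t)}$, where $w$ is continuous, $|\Re w|\le\epsilon$, and $|w(t)-w(t')|\le\epsilon$ for $|t-t'|\le1$.

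\smallskip\noindent\emph{Step 2. Modulation.}
Define
$$\alpha=(e^{-t}\mathbf 1_{t>0})*\Re w,\qquad\beta=\tfrac12e^{-|t|}*\Im w,\qquad u=u_1+iu_2=w-\alpha-i\beta .$$
Then $\alpha\in C^1$, $\beta\in C^2$, and
$$\alpha'=u_1,\qquad\beta''=-u_2,\qquad|\alpha|+|\beta'|+|u|\le C\epsilon .$$
Put $\Theta=it+\alpha+i\beta$, $\omega=1+\beta'$ and $\tilde u=e^u-1$, so that $Y=e^\Theta+e^\Theta\tilde u$.

Call a function $g$ an \emph{error} if $|g|\le H+\mu*|u|$ a.e., where $H\in L^3(\R)$ and $\mu$ is a positive measure of mass at most $C(p)\sqrt\epsilon$. No smallness of $H$ is required. Any function that is $O(\epsilon|u|)$ is an error. So is the convolution of an error with a finite measure depending only on $p$. We multiply \eqref{E:Y} by $e^{-\Theta}$ and expand its terms up to errors.

The nonlinear term is
\begin{equation}\label{E:term1}
e^{-\Theta}|Y|^\kappa Y=e^{\kappa\alpha}e^{\kappa u_1+u}=e^{\kappa\alpha}+\kappa u_1+u+\text{error}.
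\end{equation}

For fixed $t$ let $Z(s)=e^{\Theta(t-s)-\Theta(t)}$. Then $|Z(s)-e^{-is}|\le C\min(1,\epsilon s)$ for $s>0$. Let $m(\tau)=d(1+\tau)-1$ and $D=-i\partial_t$, so that $e^{-it}\D e^{it}=1+m(D)$. We have
\begin{equation}\label{E:term2}
e^{-\Theta}\D(e^\Theta\tilde u)=(1+m(D))\tilde u+c_0\int_0^\infty(e^{-is}-Z(s))\tilde u(t-s)s^{-3/2}\,ds .
\end{equation}
The integral is an error, since $\int_0^\infty\min(1,\epsilon s)s^{-3/2}ds=4\sqrt\epsilon$.

The term $\D e^\Theta$ needs an integration by parts. For $\frac12\le a\le2$ let
$$W(s,a)=\int_s^\infty e^{-ia(\sigma-s)}\sigma^{-3/2}\,d\sigma=-i\int_0^\infty e^{-a\rho}(s-i\rho)^{-3/2}\,d\rho .$$
The first expression gives $W_s=iaW-s^{-3/2}$. The second gives
$$|W|+|W_a|+|W_{aa}|\le C\min(s^{-1/2},s^{-3/2}).$$
With $W$ and $W_a$ evaluated at $(s,\omega(t-s))$,
$$\frac d{ds}\big[Z(s)W\big]=-Z(s)\big[s^{-3/2}+u_1(t-s)W-u_2(t-s)W_a\big].$$
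Therefore
\begin{align*}
\int_r^\infty(1-Z(s))s^{-3/2}\,ds={}&2r^{-1/2}-Z(r)W(r,\omega(t-r))\\
&+\int_r^\infty Z(s)\big[u_1(t-s)W-u_2(t-s)W_a\big]ds .
\end{align*}
Put $a=\omega(t-r)$. Then $Z(r)=e^{-iar}+O(r)$, so the first two terms on the right equal $\int_r^\infty(1-e^{-ia\sigma})\sigma^{-3/2}d\sigma+O(r^{1/2})$. This tends to $c_0^{-1}\sqrt{\omega(t)}$ as $r\to0$. In the last integral, replace $Z(s)$ by $e^{-is}$ and $\omega(t-s)$ by $1$. This changes the integrand by at most
$$C\big(\epsilon+\min(1,\epsilon s)\big)\min(s^{-1/2},s^{-3/2})\,|u(t-s)|,$$
which produces an error. Hence
\begin{equation}\label{E:term3}
e^{-\Theta}\D e^\Theta=\sqrt\omega+k_1*u_1-k_2*u_2+\text{error},
\end{equation}
where $k_1=c_0e^{-is}W(s,1)\mathbf 1_{s>0}$ and $k_2=c_0e^{-is}W_a(s,1)\mathbf 1_{s>0}$ are in $L^1$. An integration by parts gives $c_0\int_0^\infty e^{-i\lambda s}W(s,a)\,ds=\frac{d(\lambda)-d(a)}{i(\lambda-a)}$ for $\lambda\ne a$. From this and its derivative in $a$,
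$$\hat k_1(\tau)=\frac{m(\tau)}{i\tau},\qquad\hat k_2(\tau)=\frac{m(\tau)-\tau/2}{i\tau^2}.$$

Let $R=\sqrt\omega-e^{\kappa\alpha}$, a bounded real function. Combine \eqref{E:Y}--\eqref{E:term3} with $\tilde u=u+O(\epsilon|u|)$, and differentiate the definition of $R$. With errors $g_1,g_2,g_3$, the result is
\begin{align}
k_1*u_1-k_2*u_2+m(D)u-\kappa u_1+R&=g_1+m(D)g_2,\label{E:sys1}\\
\kappa u_1+\tfrac12u_2+R'&=g_3 .\label{E:sys2}
\end{align}

\smallskip\noindent\emph{Step 3. The symbol.}
For a symbol $b$ write $b^*(\tau)=\overline{b(-\tau)}$. Equation \eqref{E:sys1}, its complex conjugate, and \eqref{E:sys2} form a system for the real functions $(u_1,u_2,R)$, with symbol
$$\mathcal M(\tau)=\begin{bmatrix}\hat k_1+m-\kappa&im-\hat k_2&1\\(\hat k_1+m-\kappa)^*&(im-\hat k_2)^*&1\\ \kappa&\frac12&i\tau\end{bmatrix}.$$
For $\tau\ne0$, subtract $(i\tau)^{-1}$ times the last row from the other two. They become
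$$\Big((m-\kappa)\tfrac{1+i\tau}{i\tau},\ im\tfrac{1+\tau^2}{\tau^2},\ 0\Big),\qquad\Big((m^*-\kappa)\tfrac{1+i\tau}{i\tau},\ -im^*\tfrac{1+\tau^2}{\tau^2},\ 0\Big).$$
Thus
$$\det\mathcal M=-i(1+i\tau)(1+\tau^2)\frac{\Delta(\tau)}{\tau^2},\qquad\Delta=2mm^*-\kappa(m+m^*).$$
For $|\tau|\le1$ put $S=\sqrt{1+\tau}+\sqrt{1-\tau}\in[\sqrt2,2]$. Then $m+m^*=S-2$ and $2mm^*=S(S-2)$, so
$$\Delta=(S-2)(S-\kappa).$$
This is nonzero for $0<|\tau|\le1$, and $\Delta/\tau^2\to(\kappa-2)/4\ne0$ as $\tau\to0$. For $\tau>1$, $m$ is real and $\Im m^*=\sqrt{\tau-1}$. So $\Im\Delta=0$ only if $2m=\kappa$, and then $\Delta=-\kappa^2/2$. Since $\Delta^*=\Delta$ and $\mathcal M$ is continuous, $\det\mathcal M$ has no real zero.

\smallskip\noindent\emph{Step 4. Inversion.}
Let $\mathcal W$ be the algebra of functions $c+\hat g$ with $c\in\mathbb C$ and $g\in L^1(\R)$. By Wiener's lemma, an element of $\mathcal W$ with no zero on $\R\cup\{\infty\}$ is invertible in $\mathcal W$. The functions $(1+i\tau)^{-1}$ and $J(\tau)=(1+i(1+\tau))^{-1/2}$ are Fourier transforms of functions of $L^1$ norm one. Also
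$$J\,(1+m)=e^{-i\pi/4}(1-J^2)^{1/2}\in\mathcal W,$$
because the binomial series converges absolutely. So $Jm\in\mathcal W$, with value $e^{-i\pi/4}$ at infinity.

Multiply the three rows of $\mathcal M$ by $J$, $J^*$ and $(1+i\tau)^{-1}$, respectively. The new matrix $\widetilde{\mathcal M}$ has entries in $\mathcal W$. Its determinant has no real zero and equals $-2i$ at infinity. Hence $\widetilde{\mathcal M}^{-1}$ has entries in $\mathcal W$, and they depend only on $p$.

By \eqref{E:sys1} and \eqref{E:sys2}, each component of $\widetilde{\mathcal M}(D)(u_1,u_2,R)$ is an error. Convolution with finite measures acts associatively on bounded functions, so we may apply $\widetilde{\mathcal M}^{-1}(D)$. We find that $u$ itself is an error:
$$|u|\le H+\mu*|u|,\qquad H\in L^3,\qquad\mu(\R)\le C(p)\sqrt\epsilon .$$
Fix $\epsilon$ so that $\mu(\R)\le\frac12$. Since $u$ is bounded, iteration gives $|u|\le\sum_{j\ge0}\mu^{*j}*|H|$. Thus $u\in L^3(\R)$.

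Finally, $\Theta'=i\omega+u_1$ and $\omega'=-u_2$, so
$$Y=e^\Theta+O(|u|)=\frac d{dt}\Big(\frac{e^\Theta}{i\omega}\Big)+O(|u|).$$
H\"older's inequality gives $|\int_{t_1}^{t_2}Y|\le C+C\|u\|_{L^3}(t_2-t_1)^{2/3}$. Since $y$ is bounded and equals $Y$ for $t\ge T+1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:sub}]
The case $T_+<\infty$ was settled in \S\ref{S:blowup}. Let $T_+=\infty$, and take $\nu$, $\theta(t)$, $\psi_+$ from Prop. \ref{P:H1dot}. It suffices to show that \eqref{E:H1dot} also holds in $L^2$. The mass identity then follows from $U(t)\psi_+\wto0$, and cases (2) and (3) of Theorem \ref{T:main} are distinguished by $\lim|q(t)|$.

\smallskip\noindent\emph{The case $\nu>0$, with $p>3$ or $p<1+\sqrt2$.}
Apply Lemma \ref{L:radiation} to the function $\zeta$ in \eqref{E:zeta}, with $F=2q$, and call the weak limit $\zeta_+$. Fix $t$, extend $F$ by zero to $s<0$, and put $G(s)=\int_t^sF$. By Prop. \ref{P:cancel}, $|G(s)|\le C(1+|s-t|)^{2/3}$. Integrate \eqref{E:BN} by parts in $s$ and in $s'$. There are no boundary terms, because $G(t)=0$. For $N\le1$ we get
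$$|B_N(t)|\le\int_{-\infty}^t\!\int_t^\infty N^7|\Gamma''(N^2(s-s'))|\,|G(s)|\,|G(s')|\,ds'\,ds\le CN^{7-4-\frac83}=CN^{1/3}.$$
So Lemma \ref{L:radiation}(3) applies along each subsequence given by Prop. \ref{P:limit}. It follows that
$$\zeta(t)-U(t)\zeta_+-e^{i\theta(t)}(\sgn x)Q_\nu\to0\quad\text{in }L^2 .$$
For $g\in L^2$ and $t\to+\infty$, recall that $U(t)g=(4\pi it)^{-1/2}e^{ix^2/4t}\hat g(x/2t)+o(1)$ in $L^2$. Hence $(\sgn x)U(t)\zeta_+=U(t)\sgn(-i\partial_x)\zeta_++o(1)$. Multiply the last display by $\sgn x$, and add the odd part of $\psi$, which is a free wave. For some fixed $g_+\in L^2$ we obtain
$$\psi(t)-e^{i\theta(t)}Q_\nu-U(t)g_+\to0\quad\text{in }L^2 .$$
Applying $U(-t)$ and taking weak limits shows that $g_+=\psi_+$. This proves \eqref{E:resolution}.

\smallskip\noindent\emph{The case $\nu=0$, with $p>3$.}
This is a small data argument, as in \cite[\S2]{AFH}. Let $r=2(p-1)>4$ and $q_T(t)=(U(t-T)\psi(T))(0)$. The $L^4_tL^\infty_x$ Strichartz estimate gives $\|q_T\|_{L^4}\le CM(\psi)^{1/2}$. The function $\psi(T)-U(T)\psi_+$ is bounded in $L^2$ and tends to $0$ in $\dot H^1$, so $\|q_T\|_{L^\infty(T,\infty)}\to0$ as $T\to\infty$. By interpolation, $\|q_T\|_{L^r(T,\infty)}\to0$.

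On any interval $(T,T')$, Duhamel's formula and the Hardy--Littlewood--Sobolev inequality give
$$\|q\|_{L^r}\le\|q_T\|_{L^r}+C\|q\|_{L^r}^p,\qquad\|q\|_{L^4}\le\|q_T\|_{L^4}+C\|f\|_{L^{4/3}},$$
and H\"older's inequality gives $\|f\|_{L^{4/3}}\le\|q\|_{L^r}^{p-1}\|q\|_{L^4}$. For large $T$, the first inequality and continuity in $T'$ make $\|q\|_{L^r(T,\infty)}$ small. The other two then give $f\in L^{4/3}(T,\infty)$. By the dual Strichartz estimate,
$$\|U(-t_2)\psi(t_2)-U(-t_1)\psi(t_1)\|_{L^2}\le C\|f\|_{L^{4/3}(t_1,t_2)} .$$
So $U(-t)\psi(t)$ converges in $L^2$, necessarily to $\psi_+$.
\end{proof}

\end{document}
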